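\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Fo}{\mathfrak F}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathbf g}
\newcommand{\dd}{\mathbf d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\avg}{\operatorname{avg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Coulomb gas on a Jordan curve under optimal regularity]{The Coulomb gas on a Jordan curve: optimal regularity and a transition at $\beta=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity needed in the Courteaut--Johansson formula for the partition function of a Coulomb gas on a Jordan curve. For $0<\beta<4$ the formula holds for every Weil--Petersson quasicircle and every $H^{1/2}$ test function, and neither condition can be relaxed. For $\beta\ge4$ it fails for some Weil--Petersson quasicircles. The optimal Sobolev condition, on both the test function and the logarithm of the derivative of the exterior conformal map, is then $H^{1-2/\beta}$, with a logarithmic correction at $\beta=4$.
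\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be a rectifiable Jordan curve, $g$ a complex-valued function on $\gamma$, and $\beta>0$. We study the large $n$ behaviour of
\[
D_n^\beta[e^g]=\frac1{n!}\int_{\gamma^n}\prod_{\mu<\nu}|z_\mu-z_\nu|^\beta\prod_{\mu=1}^ne^{g(z_\mu)}|dz_\mu| .
\]
For $g=0$ this is the partition function $Z_{n,\beta}(\gamma)$ of $n$ charges on $\gamma$ at inverse temperature $\beta$. On the unit circle $\T$ the charges form the circular $\beta$-ensemble (C$\beta$E).

Let $\phi(z)=\capa(\gamma)z+O(1)$ map $\{|z|>1\}$ conformally onto the exterior of $\gamma$, and write
\[
\Gamma(z,w)=\log\frac{\phi(z)-\phi(w)}{\capa(\gamma)(z-w)}=-\sum_{k,l\ge1}a_{kl}z^{-k}w^{-l},\qquad
\psi(z)=\log\frac{\phi'(z)}{\capa(\gamma)}=\sum_{k\ge2}\psi_kz^{-k}.
\]
The \emph{Grunsky operator} and its real form are
\[
B=(\sqrt{kl}\,a_{kl})_{k,l\ge1},\qquad K=\begin{pmatrix}\Re B&\Im B\\ \Im B&-\Re B\end{pmatrix}.
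\]
The curve is a \emph{Weil--Petersson quasicircle} if $B$ is Hilbert--Schmidt. This is equivalent to $\sum k|\psi_k|^2<\infty$. Such curves are rectifiable quasicircles, and hence $\|B\|<1$; see \cite{TT,Bis} and \cite[Section 9.4]{Pom}. The eigenvalues of $K$ are the singular values of $B$ and their negatives. We read $\det(I+K)$ as $\det(I-BB^*)$, which equals $e^{-I^L(\gamma)/12}$ with $I^L$ the Loewner energy.

Expand $G(\theta)=g(\phi(e^{i\theta}))=\frac{a_0}2+\sum_{k\ge1}(a_k\cos k\theta+b_k\sin k\theta)$ and form the column vector $\g=\frac12\big((\sqrt k a_k)_{k\ge1},(\sqrt k b_k)_{k\ge1}\big)$. Let $\dd$ be the vector formed in the same way from $-\log|\phi'|$, and put $\g_\beta=\g+(\frac\beta2-1)\dd$. Courteaut and Johansson \cite{CJ} proved that
\begin{equation}\label{main}
R_n(\gamma,g):=\frac{e^{-na_0/2}D_n^\beta[e^g]}{Z_{n,\beta}(\T)\capa(\gamma)^{\beta n^2/2+(1-\beta/2)n}}
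\longrightarrow\frac{\exp\big(\frac2\beta\g_\beta^t(I+K)^{-1}\g_\beta\big)}{\sqrt{\det(I+K)}}
\end{equation}
as $n\to\infty$, if $\gamma$ is $C^{12+\epsilon}$ and $g$ is $C^{4+\epsilon}$. They conjectured that the Weil--Petersson condition on $\gamma$ should suffice, and left open what the right condition on $g$ is. We settle both questions. Put
\[
\sigma_k=\begin{cases}k,&\beta<4,\\ k\log(ek),&\beta=4,\\ k^{2-4/\beta},&\beta>4,\end{cases}
\qquad
\|G\|_\sigma^2=\sum_{k\ne0}\sigma_{|k|}|\hat G_k|^2,\qquad \|G\|_*^2=\sum_{k\neq0}|k||\hat G_k|^2 .
\]

\begin{thm}\label{thm1}
Let $\beta>0$. If $\|\psi\|_\sigma<\infty$ and $\|G\|_\sigma<\infty$, then \eqref{main} holds. In particular, for $0<\beta<4$ it holds for every Weil--Petersson quasicircle and every $G\in H^{1/2}(\T)$.

For every $\beta>0$, the assumption on $\psi$ may be replaced by the assumption that $K$ is trace class.
\end{thm}

In \cite{CJ} the conjecture is phrased as ``$K$ is trace class'', and this is identified with the Weil--Petersson condition. In fact $K$ is trace class exactly when $B$ is, which is a stronger requirement. The last part of Theorem \ref{thm1} proves the conjecture in this literal form. The Weil--Petersson form is true if and only if $\beta<4$, by the next theorem.

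\begin{thm}\label{thm2}
{\rm(a)} Let $\beta>0$. If $\gamma$ is rectifiable but not a Weil--Petersson quasicircle, then $R_n(\gamma,0)\to\infty$.

{\rm(b)} Let $\beta\ge4$, and let $\sigma_k'>0$ satisfy $\liminf\sigma_k'/\sigma_k=0$. There is a Weil--Petersson quasicircle with $\sum\sigma'_k|\psi_k|^2<\infty$ for which $R_n(\gamma,0)$ is unbounded. If $\beta>4$, it can be chosen to be $C^{1+s}$ for all $s<1-2/\beta$. There is also a continuous real $G\in H^{1/2}(\T)$ with $\sum\sigma'_{|k|}|\hat G_k|^2<\infty$ for which $R_n(\T,G)$ is unbounded.
\end{thm}

The right side of \eqref{main} is only defined when $G\in H^{1/2}$, so for $\beta<4$ both hypotheses of Theorem \ref{thm1} are necessary. For $\beta\ge4$ they are optimal among weighted $\ell^2$ conditions on the Fourier coefficients. We do not claim to characterize all admissible curves in that range. Applying Theorem \ref{thm1} to the multiples of $g$ gives convergence of Laplace transforms, and hence the following.

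\begin{cor}
Under the assumptions of Theorem \ref{thm1}, with $g$ real, $\sum_\mu g(z_\mu)-na_0/2$ converges in distribution to the normal law with mean $2(1-\frac2\beta)\dd^t(I+K)^{-1}\g$ and variance $\frac4\beta\g^t(I+K)^{-1}\g$.
\end{cor}

Formula \eqref{main} was conjectured by Johansson \cite{Joh22}. For $\beta=2$ he proved it for $C^{5+\epsilon}$ curves with $G\in H^{1/2}$, and he obtained the Weil--Petersson characterization when $g=0$. For general $\beta$, Johansson and Wolfs \cite{JW} recently included an external potential, assuming $C^{11+\epsilon}$ curves for the partition function and $C^{7+\epsilon}$ curves for the central limit theorem. We do not treat potentials.

On the circle, \eqref{main} was known for all $\beta$ when $G\in C^{1+\epsilon}$ \cite[Remark 2.6]{Joh98}. Gorbunov \cite{Gor} proved it for $G\in H^{1/2}$ and $\beta\le2$. The weight $k\log k$ occurs in the central limit theorem of Jiang and Matsumoto \cite{JM} for $\beta=4$, and Lambert \cite[Remark 1.3]{Lam} showed that $H^{1/2}$ is insufficient there. As recalled in \cite{Gor}, Lambert conjectured that $H^{1/2}$ suffices if and only if $\beta\le2$. Theorem \ref{thm1} shows that the threshold is $4$ instead. This agrees with the prediction of Haldane and Forrester that the bulk pair correlation contains a term $|x|^{-4/\beta}\cos2\pi x$ (see \cite{For}), which is integrable at infinity exactly when $\beta<4$. We do not use that prediction.

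For $\beta\le2$ our proof is short: we apply the Jack expansion of \cite{JM,Gor} to the exponential of a quadratic form. For $\beta>2$ the expansion is no longer dominated, and we need exponential moment bounds that are uniform in $n$. We obtain them in the Killip--Nenciu model \cite{KN} from a measure-preserving flow which moves the particles with nearly independent velocities. This flow controls everything except the modes with frequency near a multiple of $n$. Those are handled by a martingale in the Verblunsky coefficients, which produces the weights $\sigma_k$.

Section \ref{sec:jack} contains the Jack expansion and the case $\beta\le2$. Section \ref{sec:apriori} collects estimates for the C$\beta$E, and Section \ref{sec:lin} treats linear statistics. Theorem \ref{thm1} is completed in Section \ref{sec:part}, and the counterexamples are built in Section \ref{sec:opt}.

\section{Preliminaries and an expansion in Jack polynomials}\label{sec:jack}

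We normalize so that $\capa(\gamma)=1$ and $a_0=0$, and put $\alpha=2/\beta$. From now on $z_\mu=e^{i\theta_\mu}$ are the points of the C$\beta$E, $\E=\E_n$ is its expectation, and $\|\cdot\|_p$ is the corresponding $L^p$ norm. Let
\[
X_k=\sum_\mu z_\mu^{-k},\qquad S(f)=\sum_\mu f(\theta_\mu).
\]
Write $G=g_1+\overline{g_2}$, where $g_1,g_2$ are series in $z^{-k}$, $k\ge1$. Parametrizing $\gamma$ by $\phi$ gives
\begin{equation}\label{RA}
R_n(\gamma,g)=\E_n\big[e^{A_1}\overline{e^{A_2}}\big],\qquad
A_i=\frac\beta4\sum_{\mu,\nu}\Gamma(z_\mu,z_\nu)+\frac12\Big(1-\frac\beta2\Big)S(\psi)+S(g_i).
\end{equation}
Each $A_i$ has the form
\begin{equation}\label{Aform}
A=-\frac\beta4\sum_{k,l}a_{kl}X_kX_l+\sum_kc_kX_k .
\end{equation}
We call such an expression \emph{admissible} if $(\sqrt{kl}a_{kl})$ is Hilbert--Schmidt with operator norm less than $1$, and $\sum k|c_k|^2<\infty$.

Now regard the $X_k$ as independent complex Gaussians with $\E|X_k|^2=\alpha k$, and let $\Fo$ be the $L^2$ closure of the holomorphic polynomials in them. The Jack polynomials $P_\lambda$ with parameter $\alpha$, suitably normalized, are an orthonormal basis of $\Fo$. Here $P_\lambda$ has degree $|\lambda|$ when $X_k$ is given degree $k$. By \cite[VI, (10.35)--(10.37)]{Mac},
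\begin{equation}\label{jack}
\E_n[P_\lambda\overline{P_{\lambda'}}]=\delta_{\lambda\lambda'}N_\lambda(n),\qquad
N_\lambda(n)=\prod_{(i,j)\in\lambda}\Big(1+\frac{1-\alpha}{n+j\alpha-i}\Big)
\end{equation}
if $\lambda$ has at most $n$ rows; otherwise $P_\lambda$ vanishes on $\T^n$ and we set $N_\lambda(n)=0$. For fixed $\lambda$ we have $N_\lambda(n)\to1$.

\begin{lemma}\label{lem:fock}
If $A$ is admissible, then $e^A\in\Fo$, and $e^A$ depends continuously on the Hilbert--Schmidt matrix $(\sqrt{kl}a_{kl})$ and on $(\sqrt kc_k)\in\ell^2$. If $\gamma$ is Weil--Petersson and $G\in H^{1/2}$, then $\langle e^{A_1},e^{A_2}\rangle_\Fo$ is the right side of \eqref{main}.
\end{lemma}

\begin{proof}
Suppose first that only finitely many $X_k$ occur. Write $X_k=\sqrt k(x_k-iy_k)$. The vector $\mathbf x=((x_k),(y_k))$ has density proportional to $e^{-\beta|\mathbf x|^2/2}$, and $A_1+\overline{A_2}=-\frac\beta2\mathbf x^tK\mathbf x+2\g_\beta^t\mathbf x$. The Gaussian integral gives the right side of \eqref{main}, and a formula of the same kind for $\|e^A\|_\Fo^2$.

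In general, setting $X_k=0$ for $k>m$ is an orthogonal projection in $\Fo$, and these formulas converge as $m\to\infty$. This gives $e^A\in\Fo$ and the same formulas. Continuity holds because both the coefficients and the norm of $e^A$ are continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} for $\beta\le2$, and of Theorem \ref{thm2}(a)]
Expand $e^{A_i}=\sum c_\lambda^{(i)}P_\lambda$. If $z_\mu$ is replaced by $z_\mu/r$, $r<1$, then $c^{(i)}_\lambda$ is multiplied by $r^{|\lambda|}$ and the series converges uniformly on $\T^n$.

For $\beta\le2$ we have $0\le N_\lambda(n)\le1$. By Lemma \ref{lem:fock} the dilated functions therefore converge in $L^2$ as $r\to1$, and $R_n=\sum_\lambda c^{(1)}_\lambda\overline{c^{(2)}_\lambda}N_\lambda(n)$. Dominated convergence gives \eqref{main}.

Now let $\beta$ be arbitrary, $\gamma$ rectifiable and $g=0$. As $r\to1$, $\phi(\cdot/r)$ converges uniformly and $\phi'(\cdot/r)$ converges in $L^1(\T)$. Hence $R_n(\gamma,0)=\sum|c_\lambda|^2N_\lambda(n)$, and $\liminf R_n\ge\sum|c_\lambda|^2$ by Fatou's lemma. If this sum is finite, then $e^A\in\Fo$. The part of $e^A$ that is linear in the $X_k$ then shows that $\sum k|c_k|^2<\infty$, and the quadratic part shows that $B$ is Hilbert--Schmidt.
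\end{proof}

From now on $\beta>2$, so that $\alpha<1$.

\begin{lemma}\label{lem:poly}
If $A_1,A_2$ are admissible polynomials, then $\E_n[e^{A_1}\overline{e^{A_2}}]\to\langle e^{A_1},e^{A_2}\rangle_\Fo$.
\end{lemma}

\begin{proof}
A polynomial remains admissible under $X_k\mapsto r^kX_k$ for some $r>1$, so $\sum|c^{(i)}_\lambda|^2r^{2|\lambda|}<\infty$. A column of length $t\le n$ contributes to $\log N_\lambda(n)$ at most
\[
\sum_{i\le t}\frac1{n+\alpha-i}\le\frac tn\sum_{i\le n}\frac1{n+\alpha-i}\le C\,t\,\frac{\log(en)}n .
\]
Thus $N_\lambda(n)\le r^{2|\lambda|}$ for all $\lambda$ when $n$ is large, and dominated convergence applies.
\end{proof}

\section{Estimates for the circular ensemble}\label{sec:apriori}

The constants $c,C$ and those implied by $\lesssim$ depend only on $\beta$, unless stated otherwise. In particular they do not depend on $n$ or on the exponent $p\ge2$. For dyadic $N$, $f_N$ denotes the part of $f$ with frequencies $N/2<|k|\le N$. Bernstein's inequality gives, for $q\ge2$,
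\begin{equation}\label{bern}
\|f_N\|_{L^q}\lesssim N^{-1/q}\|f_N\|_*,\qquad\text{and so}\quad\|f\|_{L^q}\lesssim qM^{-1/q}\|f\|_*\ \text{ if $\hat f_k=0$ for $|k|<M$}.
\end{equation}

\subsection{Verblunsky coefficients}
Let $\eta$ and $\rho_j,\zeta_j$, $j\ge1$, be independent, with $\eta,\zeta_j$ uniform on $\T$ and $\mathbb P(\rho_j^2>t)=(1-t)^{\beta j/2}$ for $0\le t\le 1$. Put $\Phi_1=1$, $b_1=z$, and
\begin{equation}\label{szego}
\Phi_{j+1}=\Phi_j(1-\rho_j\zeta_jb_j),\qquad b_{j+1}=z\,\frac{b_j-\rho_j\bar\zeta_j}{1-\rho_j\zeta_jb_j}.
\end{equation}
Then $\Phi_j$ is a polynomial of degree less than $j$ with no zeros in the closed disc, and $b_j$ is a Blaschke product of degree $j$ with $b_j=z^j\overline{\Phi_j}/\Phi_j$ on $\T$.

Let $U=\eta b_n$. The Schur parameters of $U/z$ are $-\eta\rho_{n-1}\bar\zeta_{n-1},\dots,-\eta\rho_1\bar\zeta_1,\eta$. By Geronimus' theorem \cite{Sim} and the theorem of Killip and Nenciu \cite[Theorem 1.2 and Proposition 4.2]{KN},
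\begin{equation}\label{clark}
\frac{1+U(z)}{1-U(z)}=\sum_{\mu=1}^nw_\mu\frac{z_\mu+z}{z_\mu-z},
\end{equation}
where $(z_\mu)$ is a C$\beta$E and $(w_\mu)$ is an independent Dirichlet vector with all parameters $\beta/2$. Comparing residues shows that $1/w_\mu$ is the derivative of $\arg U(e^{i\theta})$ at $\theta_\mu$. Moreover $\Phi_n(1-U)=\prod_\mu(1-z/z_\mu)$.

Define $X_k^0$ by $\log\Phi_n=-\sum X_k^0z^k/k$. Taking logarithms, we get
\begin{equation}\label{harm}
X_k=X_k^0+\sum_{m=1}^kY_{k,m},\qquad Y_{k,m}=\frac km\int_0^{2\pi}e^{-ik\theta}U(e^{i\theta})^m\frac{d\theta}{2\pi}.
\end{equation}
Let $\E^\eta$ be the average over $\eta$. Since $Y_{k,m}$ is $\eta^m$ times a function of $b_n$, every holomorphic polynomial $F$ satisfies $\E^\eta F(X)=F(X^0)$. The next lemma reflects the fact that $\log\Phi_n$ is a martingale with a Gaussian limit; see \cite{CN}, and \cite{CMNN} for related uses of this structure.

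\begin{lemma}\label{lem:gauss}
For every holomorphic polynomial $F$ we have $\E|F(X^0)|^2\le\|F\|_\Fo^2$. Consequently
\begin{equation}\label{subg}
\E\exp\Big(2\Re\sum c_kX_k^0\Big)\le\exp\Big(\alpha\sum k|c_k|^2\Big),
\end{equation}
and $\|F(X^0)\|_p\lesssim p^{d/2}\|F\|_\Fo$ if $F$ has degree $d\le2$ in the variables $X_k$.
\end{lemma}

\begin{proof}
Averaging over $\zeta_n$ in \eqref{szego} shows that $F(X^0)$ is a martingale in $n$. So for $n'\ge n$, Jensen's inequality gives $\E|F(X^0)|^2\le\E_{n'}|F(X)|^2$. By \eqref{jack} this tends to $\|F\|_\Fo^2$. Applying the inequality to polynomial approximations of an exponential gives \eqref{subg}. Applying it to powers of $F$, and using Gaussian hypercontractivity, gives the moment bound.
\end{proof}

For smooth $G$ of mean zero, \eqref{harm} gives $S(G)=S^0(G)+Y(G)$, where
\[
S^0(G)=\sum_{k\ge1}\big(\hat G_{-k}X_k^0+\hat G_k\overline{X_k^0}\big)=\E^\eta S(G),\qquad Y(G)=\frac1\pi\int_0^{2\pi}G'(\theta)\arg(1-U(e^{i\theta}))\,d\theta .
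\]
Since $|\arg(1-U)|\le\pi/2$,
\begin{equation}\label{triv}
\|S^0(G)\|_p\lesssim\sqrt p\,\|G\|_*,\qquad|Y(G)|\lesssim\|G'\|_{L^1}.
\end{equation}

\subsection{A Poisson bound}
Bounds on correlation functions of the following kind are studied in \cite{AN}. We need constants that grow at most exponentially in the order.

\begin{lemma}\label{lem:poisson}
If $f\ge0$, then $\E e^{S(f)}\le\exp(Cn\int(e^f-1))$. Consequently
\begin{equation}\label{pois}
\|S(f)\|_p\lesssim n\int f+p\sup f ,
\end{equation}
and if $\hat G_k=0$ for $|k|<n/2$, then
\begin{equation}\label{crude}
\|S(G)\|_p\lesssim(p+\sqrt n)\|G\|_*.
\end{equation}
\end{lemma}

\begin{proof}
It suffices for the first claim to bound the $k$-point correlation function by $(Cn)^k$. At $y_1,\dots,y_k\in\T$, with respect to normalized arc length, this function equals
\[
\frac{n!}{(n-k)!}\,\frac{\Gamma(1+\frac\beta2)^k\,\Gamma(1+\frac\beta2(n-k))}{\Gamma(1+\frac\beta2n)}\prod_{i<j}|y_i-y_j|^\beta\ \E_{n-k}\prod_{i,\mu}|y_i-z_\mu|^\beta ,
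\]
where $\Gamma$ is here Euler's function. By its log-convexity, the first two factors together are at most $(Cn)^kn^{-\beta k/2}$.

Let $r=1-1/(2n)$. We have $|1-ry|^2\ge r|1-y|^2$ for $|y|\le1$, so $\prod_\mu|y_i-z_\mu|\le2|\Phi_{n-k}(y_i)|\le C|\Phi_{n-k}(ry_i)|$. By \eqref{subg} the expectation is at most
\[
C^k\prod_{i,j}|1-r^2y_i\bar y_j|^{-\beta/2}\le C^kn^{\beta k/2}r^{-\beta k^2/2}\prod_{i<j}|y_i-y_j|^{-\beta}.
\]
As $k\le n$, the bound $(Cn)^k$ follows.

For \eqref{pois}, apply the first claim to $f/\sup f$. For \eqref{crude}, note that by \eqref{bern} we have $n\int(e^{|G|}-1)\lesssim\sqrt n$ when $\|G\|_*$ is a small constant.
\end{proof}

\subsection{Local variables}
Divide the circle into $M\ge30$ arcs $I$ of length $\ell=2\pi/M$. Let $s_I$ be the centre of $I$, and let $tI$ be the concentric arc of length $t\ell$. Put
\[
y_I=(1-\ell)e^{is_I},\qquad W_I=\ell\sum_\mu\frac1{1-y_I/z_\mu},\qquad x_I=1+|W_I|,\qquad d_{\mu I}=1+|\theta_\mu-s_I|/\ell,
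\]
where distances are measured on the circle.

\begin{lemma}\label{lem:local}
{\rm(a)} We have $\sum_\mu d_{\mu I}^{-2}\lesssim x_I$. If $1\le t\le7$ and $s\in tI$, then $\ell\big|\sum_{\theta_\mu\notin(t+2)I}\cot\frac{s-\theta_\mu}2\big|\lesssim x_I$.

{\rm(b)} $\|x_I\|_p\lesssim n\ell+\sqrt p$.

{\rm(c)} If $M=n+30$, $\lambda\ge1$ and $m_I\ge0$, then
\[
\Big\|\sum_Im_Ix_I\one_{x_I>\lambda}\Big\|_p\lesssim e^{-c\lambda^2}\sum_Im_I+p\max_Im_I .
\]
\end{lemma}

\begin{proof}
The $\mu$-th term of $W_I$ is $O(1)$ and has real part at least $c\,d_{\mu I}^{-2}$. If $\theta_\mu\notin(t+2)I$, its imaginary part is $\frac\ell2\cot\frac{s-\theta_\mu}2+O(d_{\mu I}^{-2})$. This proves (a).

By \eqref{triv}, $W_I=n\ell+W_I^0+O(1)$ with $W_I^0=\ell\sum_kX_k^0y_I^k$, and (b) follows.

For (c), the matrix $\ell^2\sum_kk(y_I\bar y_{I'})^k$ has bounded absolute row sums. Let $\xi_I$ be independent standard complex Gaussians. Write $\exp(c|W_I^0|^2)$ as the average of $\exp(2\sqrt c\,\Re\xi_IW_I^0)$ and apply \eqref{subg}. For small $c$ and any set $\mathcal I$ of arcs, this gives
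\[
\E\exp\Big(2c\sum_{I\in\mathcal I}x_I^2\Big)\le C^{|\mathcal I|}.
\]
We may assume $\max m_I=1$. By convexity, $\exp(cm_Ix_I\one_{x_I>\lambda})\le1+m_Ie^{-c\lambda^2}e^{2cx_I^2}$. Expanding the product over $I$, we get $\E\exp(c\sum m_Ix_I\one_{x_I>\lambda})\le\exp(Ce^{-c\lambda^2}\sum m_I)$, which implies (c).
\end{proof}

Finally, for a smooth function $u$ on the circle let $V_u=\sum_\mu u(\theta_\mu)\partial_\mu$, where $\partial_\mu=\partial/\partial\theta_\mu$, and let
\[
D(u)=S(u')+\frac\beta2\sum_{\mu\ne\nu}\frac{u(\theta_\mu)-u(\theta_\nu)}{2\tan\frac{\theta_\mu-\theta_\nu}2}.
\]
Integration by parts gives, for $C^1$ functions $F$ on $\T^n$,
\begin{equation}\label{ibp}
\E[V_uF+FD(u)]=0 .
\end{equation}

\section{Linear statistics}\label{sec:lin}

This section proves the following estimate.

\begin{prop}\label{prop:lin}
Let $G$ be a trigonometric polynomial of mean zero, and let $G^>$ be its part with frequencies $|k|>n/2$. Then
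\[
\|S(G)\|_p\lesssim\sqrt p\,\|G\|_*+p\sqrt{\sigma_n/n}\,\|G^>\|_*\lesssim p\|G\|_\sigma .
\]
\end{prop}

The second inequality holds because $\sigma_k/k$ is nondecreasing and $\sigma_{2k}\lesssim\sigma_k$.

\subsection{A measure-preserving flow}
Let $U^t(z)=e^{-it}U(e^{it/n}z)$. The law of $U$ is invariant under multiplication by $e^{-it}$, because $\eta$ is uniform. It is invariant under rotations of $z$ by \eqref{clark}. So the flow preserves this law, and it commutes with $\E^\eta$. Under the flow, $Y_{k,m}$ is multiplied by $e^{it(k/n-m)}$, and the solutions of $U^t=1$ move with velocities $w_\mu-1/n$.

Fix a Schwartz function $\varrho$ such that $\chi(\xi)=\int\varrho(t)e^{i\xi t}dt$ is supported in $(-\frac1{32},\frac1{32})$ and $\chi(0)=1$. For a function $\Xi$ of $U$ define
\[
\A\Xi=\int\varrho(t)\,\Xi(U^t)\,dt,\qquad[\Xi]_p=\|(1-\A)(1-\E^\eta)\Xi\|_p .
\]
Then $\A Y_{k,m}=\chi(k/n-m)Y_{k,m}$, and $[\Xi]_p\lesssim\|\Xi\|_p$.

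If $\Xi$ is a smooth symmetric function of the $\theta_\mu$, we also have
\begin{equation}\label{grad}
[\Xi]_p\lesssim\Big\|\sum_\mu(w_\mu-\tfrac1n)\partial_\mu\Xi\Big\|_p\lesssim\frac{\sqrt p}n\big\||\nabla\Xi|_2\big\|_p+\frac pn\big\||\nabla\Xi|_\infty\big\|_p,
\end{equation}
where $|\cdot|_2$ and $|\cdot|_\infty$ are the $\ell^2$ and $\ell^\infty$ norms. The first inequality follows by writing $\Xi(U)-\Xi(U^t)$ as an integral along the flow.

For the second, condition on the points. Write $w_\mu=\gamma_\mu/\sum_\nu\gamma_\nu$ with independent Gamma$(\beta/2)$ variables $\gamma_\mu$; their sum is independent of $w$. For a vector $(c_\mu)$ with mean $\bar c$,
\[
\sum(w_\mu-\tfrac1n)c_\mu=\frac\alpha n\,\E\Big[\sum\gamma_\mu(c_\mu-\bar c)\,\Big|\,w\Big].
\]
Now use Jensen's inequality and Bernstein's inequality for sums of independent subexponential variables.

\subsection{The nonresonant part}

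\begin{lemma}\label{lem:nonres}
For trigonometric polynomials $G$ of mean zero, $[S(G)]_p\lesssim\sqrt p\,\|G\|_*$.
\end{lemma}

\begin{proof}
We may assume that $G$ is real. For each dyadic $N$, let $u$ be the primitive of $G_N$ with mean zero. Divide the circle into $N+30$ equal arcs $J$, and take a partition of unity $\varphi_J$, supported in $3J$, with $\varphi_J^{(i)}=O(N^i)$ for $i\le 2$. Put $u_J=\varphi_Ju$ and $c_J=\max_{i\le2}N^{1-i}\sup_{3J}|u^{(i)}|$. Summing over the arcs of all scales, we have
\[
G=\sum_Ju_J',\qquad|u_J^{(i)}|\lesssim N^{i-1}c_J\one_{3J}\quad(i\le2),\qquad\sum_Jc_J^2\lesssim\|G\|_*^2 .
\]
Normalize so that $\sum c_J^2=1$, and write $\kappa=N/n$. We sort the arcs into four classes and show that each contributes $O(\sqrt p)$.

\emph{Class 1: $c_J>p^{-1/2}$.} Here $\sum c_J\le\sqrt p$, and $|Y(u_J')|\lesssim c_J$ by \eqref{triv}.

\emph{Class 2: $c_J\le p^{-1/2}$ and $N<n$.} Fix $N$, and let $f=\sum c_J\one_{3J}$, summed over the arcs of this class and scale. Their contribution $\Xi$ to $S(G)$ satisfies $|\partial_\mu\Xi|\lesssim Nf(\theta_\mu)$. By \eqref{pois}, $\|S(f^2)\|_p\lesssim\kappa^{-1}$. So \eqref{grad} gives $[\Xi]_p\lesssim\sqrt{p\kappa}$, and we can sum over $N$.

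\emph{Class 3: $(\kappa p)^{-1/2}<c_J\le p^{-1/2}$ and $N\ge n$.} For $2^l\le\kappa<2^{l+1}$ let $f^{(l)}=\sqrt p\sum c_J\one_{3J}$, summed over the arcs of this class and scale. Then $f^{(l)}\le4$ and
\[
n\int f^{(l)}\lesssim\sqrt p\,\kappa^{-1}\sum c_J\le p\kappa^{-1/2}.
\]
For $f=\sum_lf^{(l)}$ we have $e^{cf}-1\lesssim\sum_le^{4cl}f^{(l)}$, so $n\int(e^{cf}-1)\lesssim p$ if $c$ is small. Lemma \ref{lem:poisson} gives $\|S(f)\|_p\lesssim p$, and the contribution of this class is $O(S(f)/\sqrt p)$.

\emph{Class 4: $c_J\le(\kappa p)^{-1/2}$ and $N\ge n$.} Fix $N$. We show that this scale contributes $O(\sqrt p\,\kappa^{-1/4})$, which is summable. With $f=\sum c_J\one_{3J}$ over the arcs in question, \eqref{pois} gives
\begin{equation}\label{f2}
\sup f\lesssim(\kappa p)^{-1/2},\qquad\|S(f^2)\|_p\lesssim\kappa^{-1}.
\end{equation}

Use the arcs $I$ of Lemma \ref{lem:local} with $M=n+30$, and assign each $J$ to an arc $I$ containing its centre. Let $u_I$ be the sum of the $u_J$ assigned to $I$; it is supported in $5I$. Take $\omega_I$ equal to $1$ on $5I$, supported in $7I$, with $\omega_I^{(i)}=O(n^i)$ for $i\le2$. Put
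\[
V_I=V_{\omega_I},\qquad D_I=D(\omega_I),\qquad F_I=S(u_I),\qquad S_I=S(u_I')=V_IF_I .
\]
Let $\lambda=\kappa^{1/12}$ and $\Theta_I=\Theta(W_I/\lambda)$, where $\Theta$ is a fixed smooth function equal to $1$ on the unit disc and supported in the disc of radius $2$. We write the contribution as
\[
\sum_IS_I=Z-R+\mathcal C,
\]
where, with $\Omega_I=V_I\Theta_I+\Theta_ID_I$,
\[
Z=\sum_I\big(V_I(\Theta_IF_I)+\Theta_IF_ID_I\big),\qquad R=\sum_IF_I\Omega_I,\qquad\mathcal C=\sum_I(1-\Theta_I)S_I .
\]

In the double sum defining $D_I$, the pairs with both points in $9I$ give terms of size $O(n)$ with first derivatives $O(n^2)$. The other pairs are controlled by Lemma \ref{lem:local}(a). This gives $|D_I|\lesssim nx_I^2$ and $|\partial_\mu D_I|\lesssim n^2x_Id_{\mu I}^{-2}$. Also $|\partial_\mu W_I|\lesssim nd_{\mu I}^{-2}$, $|V_IW_I|\lesssim nx_I$ and $|\partial_\mu V_IW_I|\lesssim n^2d_{\mu I}^{-2}$. Hence
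\[
|\Omega_I|\lesssim n\lambda^2,\qquad|\partial_\mu\Omega_I|\lesssim n^2\lambda^2d_{\mu I}^{-2},
\]
and $\Theta_I$, $\Omega_I$ vanish when $x_I>3\lambda$.

Put $f_I=\one_{x_I\le3\lambda}\sum_{\theta_\mu\in5I}f(\theta_\mu)$ and $t_\mu=\sum_If_Id_{\mu I}^{-2}$. By Lemma \ref{lem:local}(a) and the Cauchy--Schwarz inequality,
\[
|t|_\infty\lesssim\lambda\sup f,\qquad|t|_2^2\lesssim\sum_If_I^2x_I\lesssim\lambda^2S(f^2).
\]
When $x_I\le3\lambda$, we have $N|F_I|+|S_I|\lesssim f_I$ and $N|\partial_\mu F_I|+|\partial_\mu S_I|\lesssim Nf_Id_{\mu I}^{-2}$. Therefore
\[
|\partial_\mu R|\lesssim n\lambda^2t_\mu,\qquad|\partial_\mu Z|\lesssim N\lambda^2t_\mu,\qquad|\xi_\mu|\lesssim t_\mu/N,\quad\text{where }\xi_\mu=\sum_I\Theta_IF_I\omega_I(\theta_\mu).
\]
By \eqref{grad} and \eqref{f2}, $[R]_p\lesssim\sqrt p\,\lambda^3\kappa^{-1/2}=\sqrt p\,\kappa^{-1/4}$.

By \eqref{ibp}, $\E|Z|^p=-(p-1)\E[|Z|^{p-2}\xi\cdot\nabla Z]$. H\"older's inequality then gives
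\[
\|Z\|_p^2\le p\,\|\xi\cdot\nabla Z\|_{p/2}\lesssim p\lambda^4\kappa^{-1}.
\]

It remains to treat $\mathcal C$, which is linear in the $u_J$. Split it as $\mathcal C_1+\mathcal C_2$, according to whether or not $c_J>\kappa^{-2}p^{-1/2}$. In each case let $m_I$ be the largest $c_J$ of that kind assigned to $I$. In the first case $\sum m_I\le\kappa^2\sqrt p$ and $|\mathcal C_1|\lesssim\sum m_Ix_I\one_{x_I>\lambda}$. Lemma \ref{lem:local}(c) gives
\[
\|\mathcal C_1\|_p\lesssim\sqrt p\,\big(\kappa^2e^{-c\lambda^2}+\kappa^{-1/2}\big).
\]
In the second case $|\partial_\mu\mathcal C_2|\lesssim N\sum_Im_I\one_{x_I>\lambda}d_{\mu I}^{-2}$. So $|\nabla\mathcal C_2|_\infty\lesssim N\kappa^{-2}p^{-1/2}$ and $|\nabla\mathcal C_2|_2^2\lesssim N^2\sum m_I^2x_I\one_{x_I>\lambda}$. Lemma \ref{lem:local}(c) and \eqref{grad} give $[\mathcal C_2]_p\lesssim\sqrt p\,(\kappa e^{-c\lambda^2}+\kappa^{-1})$. All these bounds are $O(\sqrt p\,\kappa^{-1/4})$.
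\end{proof}

\begin{cor}\label{cor:array}
If $(c_{k,m})$ is a finite array with $c_{k,m}=0$ whenever $|k/n-m|<\frac1{32}$, then
\[
\Big\|\sum c_{k,m}Y_{k,m}\Big\|_p\lesssim\sqrt p\,\Big(\sum k|c_{k,m}|^2\Big)^{1/2}.
\]
\end{cor}

\begin{proof}
Let $g_s=\sum c_{k,m}e^{-ims}z^{-k}$. The sum in question is the average over $s\in[0,2\pi]$ of $(1-\A)Y(g_s)$, evaluated at $e^{is}U$. Apply Lemma \ref{lem:nonres} and Parseval's identity in $s$.
\end{proof}

\subsection{The resonant part}
For a finite array $h=(h_{m,q})$, indexed by $m\ge1$ and $q\in\mathbb Z$, put
\[
T_j[h]=\sum_{m,q}h_{m,q}\,\eta^m\int_0^{2\pi}e^{-i(mj+q)\theta}b_j(e^{i\theta})^m\frac{d\theta}{2\pi},\qquad|h|^2=\sum_{m,q}m|h_{m,q}|^2 .
\]

\begin{lemma}\label{lem:res}
Let $\tau=\sqrt{\sigma_n}/n$. If $h$ is supported in $|q|\le n/8$, then $\|T_n[h]\|_p\lesssim p\,\tau|h|$.
\end{lemma}

\begin{proof}
Let $Y^{(j)}_{k,m}$ denote the variables \eqref{harm} for $j$ particles. If $h$ is supported in $|q|\le j/8$, then
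\[
T_j[h]=\sum_{m,q}\frac mkh_{m,q}Y^{(j)}_{k,m},\qquad k=mj+q .
\]
This is obtained from the $j$-particle statistic $S(\sum\frac mkh_{m,q}z^{-k})$ by an average along the flow, with a multiplier equal to $1$ on $[-\frac18,\frac18]$ and supported in $(-\frac12,\frac12)$. So \eqref{crude} gives
\begin{equation}\label{Tcrude}
\|T_j[h]\|_p\lesssim(1+p/\sqrt j)\,|h| .
\end{equation}
Since $\tau\ge n^{-1/2}$, this proves the lemma for $p\ge n$. Assume from now on that $p<n$.

\emph{One step of the recursion.} Expand
\[
\Big(\frac{1-\rho e^{-it}}{1-\rho e^{it}}\Big)^m=\sum_{r\in\mathbb Z}e_{m,r}(\rho)e^{irt}.
\]
Multiply by $e^{imt}$ and apply Parseval's identity to the derivative. This gives $\sum_r(1+\frac rm)^2|e_{m,r}|^2=\frac{1+\rho^2}{1-\rho^2}$.

The binomial series gives $e_{m,0}={}_2F_1(-m,m;1;\rho^2)=\frac12(L_m(x)+L_{m-1}(x))$, where $x=1-2\rho^2$ and $L_m$ is the Legendre polynomial. By Laplace's integral, $|L_m(x)|\le(1+x^2)/2$ for $m\ge2$. Also $L_1(x)=x$ and $e_{1,0}=1-\rho^2$. It follows that $\varepsilon_m(\rho):=e_{m,0}(\rho)\one_{\rho\le1/2}$ satisfies
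\begin{equation}\label{eps}
|\varepsilon_m(\rho)|\le1-\rho^2,\qquad\one_{\rho\le1/2}\sum_{r\ne0}(1+\tfrac rm)^2|e_{m,r}(\rho)|^2\lesssim1-\varepsilon_m(\rho)^2 .
\end{equation}

Let $h$ be supported in $|q|\le j/8$, and write $\varepsilon(\rho)h$ for the array $(\varepsilon_m(\rho)h_{m,q})$. By \eqref{szego},
\begin{equation}\label{step}
T_{j+1}[h]=T_j[\varepsilon(\rho_j)h]+\Delta_j[h]+\one_{\rho_j>1/2}T_{j+1}[h],
\end{equation}
where
\[
\Delta_j[h]=\one_{\rho_j\le1/2}\sum_{m,q}\sum_{r\ne0}h_{m,q}\,e_{m,r}(\rho_j)(\zeta_j\bar\eta)^r\,\frac{m+r}k\,Y^{(j)}_{k,m+r},\qquad k=mj+q .
\]
Only terms with $1\le m+r\le k$ occur, and all satisfy $|k/j-(m+r)|\ge\frac78$. The function $\eta b_j$ is independent of $\zeta_j\bar\eta$ and of $\rho_j,\rho_{j+1},\dots$. Hence Corollary \ref{cor:array} and \eqref{eps} give
\begin{equation}\label{incr}
\E\big[|\Delta_j[h]|^p\,\big|\,\rho_j,\rho_{j+1},\dots\big]^{1/p}\lesssim\sqrt{p/j}\,\big(|h|^2-|\varepsilon(\rho_j)h|^2\big)^{1/2}.
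\end{equation}
This remains true when $h$ depends on $\rho_{j+1},\rho_{j+2},\dots$.

\emph{Iteration.} Let $n_i=\lceil2^{-i}n\rceil$, and let $i_*$ be the last index with $n_{i_*}\ge p$, so that $n_{i_*}<2p$. Put $Q_i=\{|q|\le n_i/8\}$, and
\[
h^j=\varepsilon(\rho_j)\cdots\varepsilon(\rho_{n-1})h,\qquad\pi_j=\prod_{l=j}^{n-1}(1-\rho_l^2).
\]
By \eqref{eps}, $|h^j|\le\pi_j|h|$ entry by entry. Since $\E\pi_j^p=\prod_{l=j}^{n-1}\frac l{l+\alpha p}\le\big(\frac{j+\alpha p}n\big)^{\alpha p}$, we have
\begin{equation}\label{pi}
\|\pi_j\|_p\lesssim(j/n)^\alpha\quad(j\ge p),\qquad\sum_{i\le i_*}\frac1{n_i}\Big(\frac{n_i}n\Big)^{2\alpha}\lesssim\tau^2 .
\end{equation}
The second inequality is where the three cases in the definition of $\sigma_n$ arise. It also shows that $\sqrt p\,(p/n)^\alpha\lesssim p\tau$.

For $n_{i+1}\le j<n_i$, put $\Delta_j=\Delta_j[h^{j+1}\one_{Q_{i+1}}]$ and $\Delta_j'=\one_{\rho_j>1/2}T_{j+1}[h^{j+1}\one_{Q_{i+1}}]$. Iterating \eqref{step} gives
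\[
T_n[h]=T_{n_{i_*}}[h^{n_{i_*}}\one_{Q_{i_*}}]+\sum_{i<i_*}T_{n_i}[h^{n_i}\one_{Q_i\setminus Q_{i+1}}]+\sum_j\Delta_j'+\sum_j\Delta_j .
\]
We estimate the four terms in turn, noting that $h^j$ is independent of $\eta b_j$.

By \eqref{Tcrude} and \eqref{pi}, the first term has norm $O(\sqrt p\,(p/n)^\alpha|h|)$.

In the second term $\frac1{16}<|q|/n_i\le\frac18$. By Corollary \ref{cor:array}, the $i$-th summand has norm $O(\sqrt{p/n_i}\,(n_i/n)^\alpha|h\one_{Q_i\setminus Q_{i+1}}|)$. The sum is $O(\sqrt p\,\tau|h|)$ by the Cauchy--Schwarz inequality.

At most one $\Delta'_j$ is nonzero, because $h^{j+1}=0$ if $\rho_l>\frac12$ for some $l>j$. Condition on $\rho_{j+1},\rho_{j+2},\dots$, and use the Cauchy--Schwarz inequality and \eqref{Tcrude}. This gives
\[
\E\Big|\sum_j\Delta_j'\Big|^p\le\sum_{j\ge p}(3/4)^{\beta j/4}\big(C\sqrt p\,(j/n)^\alpha|h|\big)^p\le\big(C\sqrt p\,(p/n)^\alpha|h|\big)^p .
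\]

Finally, given $\eta$ and all the $\rho_l$, the $\Delta_j$ are martingale differences with respect to the $\zeta_j$. Let $\tilde\Delta_j$ be $\Delta_j$ with $\zeta_j$ replaced by an independent copy. The differences $\Delta_j-\tilde\Delta_j$ are conditionally symmetric. For such differences the square function inequality holds with constant $C\sqrt p$ \cite{Hit}. Together with Jensen's inequality this gives
\[
\Big\|\sum\Delta_j\Big\|_p\le\Big\|\sum(\Delta_j-\tilde\Delta_j)\Big\|_p\lesssim\sqrt p\,\Big\|\Big(\sum|\Delta_j|^2+|\tilde\Delta_j|^2\Big)^{1/2}\Big\|_p .
\]
Consider one block $n_{i+1}\le j<n_i$, and put $s_j^2=|h^{j+1}\one_{Q_{i+1}}|^2-|h^j\one_{Q_{i+1}}|^2$. Then $\sum s_j^2\le v:=\pi_{n_i}^2|h|^2$, and $v$ and $s_j$ are functions of $\rho_j,\rho_{j+1},\dots$. By H\"older's inequality and \eqref{incr},
\[
\E\Big(\sum_j|\Delta_j|^2\Big)^{p/2}\le\E\Big[v^{p/2-1}\sum_{j:\,s_j\neq0}s_j^{2-p}|\Delta_j|^p\Big]\le(Cp/n_i)^{p/2}\,\E v^{p/2}.
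\]
The same bound holds for $\tilde\Delta_j$. Summing over the blocks in $L^{p/2}$ and using \eqref{pi}, we obtain $\|\sum\Delta_j\|_p\lesssim p\tau|h|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
By conjugation it suffices to consider $G=\sum_{k\ge1}c_kz^{-k}$. Write
\[
S(G)=S^0(G)+(1-\A)Y(G)+\A Y(G).
\]
The first two terms have norm $O(\sqrt p\|G\|_*)$ by \eqref{triv} and Lemma \ref{lem:nonres}. The third is $T_n[h]$, with $h_{m,q}=\chi(q/n)\frac kmc_k$ and $k=mn+q$. Since $|h|\lesssim\sqrt n\,\|G^>\|_*$, Lemma \ref{lem:res} finishes the proof.
\end{proof}

\section{The partition function}\label{sec:part}

Let $\Psi=-\sum\psi_kz^{1-k}/(k-1)$, so that $\Psi'=\psi$. We split the Grunsky kernel into its linearization in $\psi$ and a remainder:
\[
\Gamma=H+E,\qquad H(z,w)=\frac{\Psi(z)-\Psi(w)}{z-w}=\sum_{k\ge2}\frac{\psi_k}{k-1}\sum_{\substack{i,j\ge1\\i+j=k}}z^{-i}w^{-j}.
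\]
Then the exponent in \eqref{RA} becomes
\begin{equation}\label{split}
A_i=\frac12\Lambda(\psi)+\frac\beta4\sum_{\mu,\nu}E(z_\mu,z_\nu)+S(g_i),\qquad\Lambda(\psi)=\frac\beta2\sum_{\mu,\nu}H(z_\mu,z_\nu)+\Big(1-\frac\beta2\Big)S(\psi).
\end{equation}

\subsection{The linearized term}
Put $v=\Psi/z$ and $u=-iv$. For $z=e^{is}$ and $w=e^{it}$,
\[
H(z,w)=\frac{v(z)+v(w)}2+\frac{u(z)-u(w)}{2\tan\frac{s-t}2},\qquad\psi=v+\frac{du}{ds}.
\]
Hence
\begin{equation}\label{trade}
\Lambda(\psi)=D(u)+\Big(1+\frac\beta2(n-1)\Big)S(v).
\end{equation}
We estimate $D(u)$ by a change of variables, a method that goes back to \cite{Joh88}. Since $u'$ need not be uniformly bounded, the map has to be built arc by arc.

\begin{lemma}\label{lem:D}
Let $M\ge30$, and let $u$ be a trigonometric polynomial with $\hat u_k=0$ for $|k|<M/20$. Then $\|D(u)\|_p\lesssim(p+n^2/M^2)\|u'\|_*$.
\end{lemma}

\begin{proof}
We may assume that $u$ is real and that $f=u'$ has $\|f\|_*=\delta$, a small constant. Use the $M$ arcs of Lemma \ref{lem:local} and put $m_I=\avg_I(f^2e^{|f|}+\ell^{-2}u^2)$, where $\avg$ denotes the average. By \eqref{bern}, $\sum m_I\lesssim\delta^2$. Also $\sup_I|u|\lesssim\ell\sqrt{m_I}$.

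Define a homeomorphism $h$ of the circle by requiring $h(s)=s+u(s)$ at the endpoints of the arcs, and
\[
h'=e^{f-c_I}\ \text{ on }I,\qquad e^{c_I}=\frac{\avg_Ie^f}{1+\avg_If}.
\]
Then $0\le c_I\lesssim m_I$, and $e(s)=h(s)-s-u(s)$ satisfies $|e|\lesssim\ell m_I$ on $I$. Changing variables by $h$ gives $\E e^{\mathcal J}=1$, where
\[
\mathcal J=S(\log h')+\frac\beta2\sum_{\mu\ne\nu}L(\theta_\mu,\theta_\nu),\qquad L(s,t)=\log\Big|\frac{\sin\frac12(h(s)-h(t))}{\sin\frac12(s-t)}\Big| .
\]

Let $s\in I$ and $t\in I'$. If the two arcs are equal or adjacent, Jensen's inequality gives
\[
\log\frac{h(s)-h(t)}{s-t}\ge\frac{u(s)-u(t)}{s-t}-\max(c_I,c_{I'}).
\]
Since $\log(\sin y/y)$ is smooth near $0$, it follows that
\[
L(s,t)\ge\frac{u(s)-u(t)}{2\tan\frac{s-t}2}-C(m_I+m_{I'}).
\]
For all other pairs of arcs, Taylor's formula gives
\[
L(s,t)=\frac{u(s)-u(t)}{2\tan\frac{s-t}2}+\frac{e(s)-e(t)}{2\tan\frac{s-t}2}+O\Big(\frac{\ell^2(m_I+m_{I'})}{|s-t|^2}\Big).
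\]
The middle terms add up to $\sum_I\sum_{\theta_\mu\in I}e(\theta_\mu)\sum_{\theta_\nu\notin3I}\cot\frac{\theta_\mu-\theta_\nu}2$. Lemma \ref{lem:local}(a) now yields
\[
D(u)\le\mathcal J+C\sum_Im_Ix_I^2 .
\]
We have $\|\mathcal J_+\|_p\lesssim p$, and $\|x_I^2\|_p\lesssim p+n^2\ell^2$ by Lemma \ref{lem:local}(b). This bounds the positive part of $D(u)$. Replacing $u$ by $-u$ bounds the negative part.
\end{proof}

\begin{prop}\label{prop:hankel}
If $\psi=\sum_{k\ge2}\psi_kz^{-k}$ is a polynomial, then $\|\Lambda(\psi)\|_p\lesssim p\|\psi\|_\sigma$.
\end{prop}

\begin{proof}
Split $\psi$ at the frequency $k_0=n/(2\sqrt p)$ and treat the two parts separately.

Suppose that $\psi$ has only frequencies $k>k_0$. Lemma \ref{lem:D}, with $M=\lceil k_0\rceil+30$, gives $\|D(u)\|_p\lesssim p\|\psi\|_*$. Proposition \ref{prop:lin} gives
\[
n\|S(v)\|_p\lesssim\frac{n\sqrt p}{k_0}\|\psi\|_*+p\sqrt{\sigma_n/n}\,\|\psi^>\|_*\lesssim p\|\psi\|_\sigma .
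\]
Now use \eqref{trade}.

Suppose instead that $\psi$ has only frequencies $k\le k_0$. As a polynomial in the $X_k$, $\Lambda(\psi)$ satisfies $\|\Lambda(\psi)\|_\Fo\lesssim\|\psi\|_*$. So $\|\E^\eta\Lambda(\psi)\|_p\lesssim p\|\psi\|_*$ by Lemma \ref{lem:gauss}. The rest, $(1-\E^\eta)\Lambda(\psi)$, is a sum of terms which the flow multiplies by $e^{it(k/n-m)}$ with $k\le n/2$ and $m\ge1$. These terms are annihilated by $\A$. Hence the rest has norm at most $\sum_N[\Lambda(\psi_{(N)})]_p$, where $\psi_{(N)}$, $N\le2k_0$, are the dyadic parts of $\psi$.

Fix $N$, and let $H$ be the kernel of $\psi_{(N)}$, viewed as a function of two angles. Then $\partial_\mu\Lambda(\psi_{(N)})=y(\theta_\mu)$, where
\[
y(s)=\beta\sum_\nu\partial_sH(s,\theta_\nu)+\Big(1-\frac\beta2\Big)\partial_s\psi_{(N)}(s)
\]
is a trigonometric polynomial of degree at most $N$. For fixed $s$, the sum over $\nu$ is a linear statistic with frequencies at most $n/2$. Proposition \ref{prop:lin} and Parseval's identity give
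\[
\int\|y(s)\|_{2p}^2\,ds\lesssim p\int\|\partial_sH(s,\cdot)\|_*^2\,ds+N\|\psi\|_*^2\lesssim pN\|\psi\|_*^2 .
\]
Convolution with a de la Vall\'ee Poussin kernel shows that $|y(\theta)|^2\lesssim\int|y(s)|^2f(\theta-s)\,ds$, where $f(\theta)=N(1+N|\theta|)^{-2}$. By \eqref{pois}, $\|S(f(\cdot-s))\|_p\lesssim n+pN$. Therefore
\[
\big\||\nabla\Lambda|_2\big\|_p^2\lesssim pN(n+pN)\|\psi\|_*^2,\qquad\big\||\nabla\Lambda|_\infty\big\|_p^2\lesssim pN^2\|\psi\|_*^2 .
\]
By \eqref{grad}, $[\Lambda(\psi_{(N)})]_p\lesssim p\big(\sqrt{N/n}+\sqrt p\,N/n\big)\|\psi\|_*$. The sum over dyadic $N\le n/\sqrt p$ is $O(p\|\psi\|_*)$.
\end{proof}

\subsection{The remainder}
For a symmetric kernel $F=\sum_{k,l\ge1}F_{kl}z^{-k}w^{-l}$ put
\[
\|F\|_\diamond=\Big(\sum kl|F_{kl}|^2\Big)^{1/2}+\|\partial_z\partial_wF\|_{L^1(\T^2)}.
\]

\begin{lemma}\label{lem:rem}
If $F$ is a polynomial, then $\|\sum_{\mu,\nu}F(z_\mu,z_\nu)\|_p\lesssim p\|F\|_\diamond$.
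\end{lemma}

\begin{proof}
Apply $S=S^0+Y$ in each variable. The term $\sum F_{kl}X_k^0X_l^0$ is bounded by Lemma \ref{lem:gauss}. The term with $Y$ in both variables is $O(\|\partial_z\partial_wF\|_{L^1})$. By \eqref{triv}, the mixed terms have norm $O(\sqrt p\int\|\partial_wF(\cdot,w)\|_*|dw|)$. Finally, Hardy's inequality gives $\|f\|_*\lesssim\|f'\|_{L^1}$ for series $f$ in $z^{-1}$.
\end{proof}

\begin{lemma}\label{lem:geom}
If $\gamma$ is a Weil--Petersson quasicircle, then $\|E\|_\diamond<\infty$. If $B$ is trace class, then also $\|H\|_\diamond+\|\psi'\|_{L^1}<\infty$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\gamma$. The first part of the norm is finite for both $\Gamma$ and $H$, so we only consider the mixed derivative. With $T=\psi(z)+\psi(w)-2H(z,w)$, differentiation gives
\begin{equation}\label{dd}
\partial_z\partial_wH=\frac T{(z-w)^2},\qquad\partial_z\partial_wE=\frac{e^{T-2E}-1-T}{(z-w)^2}.
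\end{equation}

Let $\Omega(x)=x^2e^x$ and $W(z,w)=\Omega(4|\psi(z)-\psi(w)|)$. We claim that
\begin{equation}\label{W}
\iint_{\T^2}\frac{W(z,w)}{|z-w|^2}\,|dz||dw|<\infty .
\end{equation}
By \eqref{bern}, for $q\ge2$ and any $f$ we have $\|f(\cdot+t)-f\|_{L^q}\lesssim\sum_N\min(1,N|t|)N^{-1/q}\|f_N\|_*$. Young's inequality over the dyadic scales then gives
\[
\iint\frac{|f(z)-f(w)|^q}{|z-w|^2}\le(Cq\|f\|_*)^q,
\]
with $C$ absolute. Write $\psi$ as a polynomial plus a function of small norm, and sum the exponential series. This proves \eqref{W}.

We now bound $\|\partial_z\partial_wE\|_{L^1}$ for the dilations $r\phi(\cdot/r)$, uniformly as $r\to1$. This places $\partial_z\partial_wE$ in the Hardy space $H^1$ of the bidisc, which suffices. By convexity, dilation increases neither the integral \eqref{W} nor the quantity
\[
\sup_{|I|\le\delta}\avg_{I\times I}W,
\]
where $I$ runs over arcs. By \eqref{W}, this quantity tends to $0$ with $\delta$. Fix $\delta$ so that it is less than $1/4$.

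Let $z,w$ be the endpoints of an arc $I$ with $|I|\le\delta$. The complex measure $d\zeta/(z-w)$ on $I$ has mass $1$ and total variation at most $2$. The integrals of $\psi$ and $e^\psi$ against it are $H$ and $e^\Gamma$. Thus
\[
e^E-1=\int_I\big(e^{\psi(\zeta)-H}-1-(\psi(\zeta)-H)\big)\frac{d\zeta}{z-w}.
\]
By Jensen's inequality, $|e^E-1|\le2\avg_{I\times I}W\le\frac12$. Since $E$ is continuous and vanishes on the diagonal, $|E|\lesssim\avg_{I\times I}W$. Similarly, $\Omega(|T|)\le\avg_IW(z,\cdot)+\avg_IW(w,\cdot)$.

The second numerator in \eqref{dd} is $O(\Omega(|T|)+|E|)$. By Fubini's theorem, the integral of $|\partial_z\partial_wE|$ over these pairs $(z,w)$ is therefore bounded by a multiple of \eqref{W}.

For the remaining pairs, $|\phi(z/r)-\phi(w/r)|$ is bounded below. There $\partial_z\partial_w\Gamma$ and $\partial_z\partial_wH$ are bounded in $L^1$, because $\phi'$ and $\psi$ belong to the Hardy space $H^1$. This proves the first claim.

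Now suppose that $B$ is trace class. The Schwarzian derivative of $\phi$ is
\[
\psi''-\tfrac12(\psi')^2=6\,\partial_z\partial_w\Gamma(z,z)=-6\sum_{k,l}B_{kl}\,(\sqrt k\,z^{-k-1})(\sqrt l\,z^{-l-1}).
\]
The functions $\sqrt k\,z^{-k-1}$ are orthogonal and have equal norms in $L^2(\{|z|>1\})$. The singular value decomposition of $B$ shows that the Schwarzian is area integrable. Since $\psi'$ is square integrable, $\psi''$ is area integrable too.

Thus $\psi$ lies in the Besov class $B^1_{1,1}$. That is, $\psi$ is a sum over dyadic $N$ of polynomials $f$ in $z^{-1}$, of degree at most $N$, such that the numbers $N\|f\|_{L^1}$ are summable \cite[Appendix 2]{Pel}. For one such $f$, the function $T$ is an error term in the trapezoidal rule. Hence
\[
\int|T(z,e^{it}z)|\,|dz|\lesssim\min(1,N^2t^2)\|f\|_{L^1}.
\]
By \eqref{dd}, $f$ contributes $O(N\|f\|_{L^1})$ to $\|\partial_z\partial_wH\|_{L^1}$. By Bernstein's inequality it contributes the same amount to $\|\psi'\|_{L^1}$.
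\end{proof}

\subsection{Proof of Theorem \ref{thm1} for $\beta>2$}
Let $A$ be $A_1$ or $A_2$. Let $A^{(m)}$ be its Fej\'er mean, obtained by multiplying the part of degree $d$ by $(1-d/m)_+$. This is a polynomial, and it is an average of rotations of $A$. Its matrix therefore has norm at most $\|B\|$, and its coefficients converge to those of $A$ in the sense of Lemma \ref{lem:fock}.

The Fej\'er means of $\psi$ and $g_i$ converge in $\|\cdot\|_\sigma$. Those of $E$ converge in $\|\cdot\|_\diamond$, by Lemma \ref{lem:geom}. Apply Propositions \ref{prop:lin} and \ref{prop:hankel} and Lemma \ref{lem:rem} to the decomposition \eqref{split} of $A^{(m')}-A^{(m)}$. Since $A^{(m')}\to A$ in $L^2(\T^n)$, Fatou's lemma gives
\begin{equation}\label{key}
\|A-A^{(m)}\|_p\le\epsilon_m\,p\quad\text{for all $n\ge1$ and $p\ge2$},\qquad\text{where }\epsilon_m\to0 .
\end{equation}
In the trace class case \eqref{key} holds as well. There we estimate $\Lambda$ by Lemma \ref{lem:rem} and \eqref{triv}, using the second part of Lemma \ref{lem:geom}.

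Choose $q>1$ with $q\|B\|<1$, and let $q'$ be the conjugate exponent. By Lemmas \ref{lem:fock} and \ref{lem:poly}, $\lim_n\|e^{A^{(m)}}\|_{2q}$ exists and is bounded uniformly in $m$. By \eqref{key},
\[
\sup_n\big\|e^{A-A^{(m)}}-1\big\|_{2q'}\le\sum_{k\ge1}\frac{(2q'k\epsilon_m)^k}{k!}\longrightarrow0\qquad(m\to\infty).
\]
H\"older's inequality gives $\lim_m\limsup_n\|e^A-e^{A^{(m)}}\|_2=0$. Hence, by \eqref{RA} and Lemmas \ref{lem:poly} and \ref{lem:fock},
\[
\lim_{n\to\infty}R_n(\gamma,g)=\lim_{m\to\infty}\big\langle e^{A_1^{(m)}},e^{A_2^{(m)}}\big\rangle_\Fo=\langle e^{A_1},e^{A_2}\rangle_\Fo,
\]
which is the right side of \eqref{main}.\qed

\section{Optimality for $\beta\ge4$}\label{sec:opt}

\begin{lemma}\label{lem:lower}
For $\beta\ge4$ and large $n$, we have $\E_n|X_n|^2\ge c\sigma_n$ and $\E_n|\Lambda(z^{-n})|^2\ge c\sigma_n$.
\end{lemma}

\begin{proof}
For $\beta=4$, Dyson's two-point function \cite[Chapter 11]{Meh} gives
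\[
\E_n|X_n|^2=\frac n2+\frac n4\sum_{i=1}^n\frac1{i-1/2};
\]
see also \cite{JM}.

For $\beta>4$ we use the elementary symmetric function $e_n=\prod z_\mu^{-1}$. It has modulus $1$ and is a multiple of the Jack polynomial $P_{(1^n)}$. The coefficient of $X_n$ in $e_n$ is $\pm1/n$, so $\langle X_n,e_n\rangle_\Fo=\pm\alpha$. By \eqref{jack},
\[
\|X_n\|_2\ge|\E_n[X_n\overline{e_n}]|=\alpha N_{(1^n)}(n)=\frac{\alpha\,n!}{\alpha(\alpha+1)\cdots(\alpha+n-1)}\ge cn^{1-\alpha}.
\]

For the second bound, take $\psi=z^{-n}$ in \eqref{trade}, so that $v=-z^{-n}/(n-1)$. By \eqref{ibp},
\[
\E_n\big[\Lambda(z^{-n})\overline{X_n}\big]=\frac{n^2}{n-1}-\Big(\frac\beta2+\frac1{n-1}\Big)\E_n|X_n|^2 .
\]
Since $\sigma_n/n\to\infty$, the last term dominates, and the Cauchy--Schwarz inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(b)]
Since $k/\sigma_k\to0$, we may assume that $\sigma'_k\ge k$. Choose an increasing sequence of integers $k_j\ge\exp(2^j)$ with $\sigma'_{k_j}\le16^{-j}\sigma_{k_j}$, and put
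\[
\epsilon_j=\frac{2^j}{10\sqrt{\sigma_{k_j}}},\qquad\psi=\sum_{j\ge1}\pm\,\epsilon_jz^{-k_j}.
\]
Then $\sum\sigma'_{k_j}\epsilon_j^2<\infty$ and $\sum\epsilon_j\le\frac1{10}$.

The function $e^\psi$ has no $z^{-1}$ term, so it has a primitive $\phi$ on $\{|z|\ge1\}$, and $|\phi'-1|<\frac12$. Any two points $z,w$ of this set are joined within it by a path of length at most $\frac\pi2|z-w|$. Hence $\phi$ is injective, and $\gamma=\phi(\T)$ is a $C^1$ Weil--Petersson quasicircle. If $\beta>4$, then $\sum k_j^s\epsilon_j<\infty$ for every $s<1-2/\beta$, so $\gamma$ is $C^{1+s}$.

We choose the signs inductively. Let $n=k_j$, and let $F$ be the part of degree $n$ of $e^{A}$, where $A=A_1=A_2$ and $g=0$. By \eqref{jack}, $R_n(\gamma,0)\ge\E_n|F|^2$. Now $F=\pm\frac12\epsilon_j\Lambda(z^{-n})+F'$, where $F'$ depends only on the terms of $\psi$ with smaller index. By the parallelogram law and Lemma \ref{lem:lower}, one of the two signs gives
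\[
R_{k_j}(\gamma,0)\ge\tfrac14\epsilon_j^2\,\E_n|\Lambda(z^{-n})|^2\ge c\,4^j
\]
for large $j$.

On the circle, take $G=\sum\pm2\epsilon_j\cos k_j\theta$, for which $A=\sum\pm\epsilon_jX_{k_j}$. The same argument, with the first bound of Lemma \ref{lem:lower}, gives $R_{k_j}(\T,G)\ge c\,4^j$ for large $j$.
\end{proof}

\end{document}
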